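\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,enumitem}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remk}[theorem]{Remark}
\newtheorem*{known}{Theorem}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Geodesics cross any pattern with a deterministic frequency in first-passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
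Consider first-passage percolation on $\Z^d$, $d\ge2$, with i.i.d.\ passage times having a log-concave density, for instance exponential or uniform. Jacquet showed that a geodesic crosses every valid pattern at least linearly often. We prove that the number of crossings obeys a law of large numbers, with exponentially unlikely deviations, and that the same holds for the sum of any bounded local observable. In particular, the rescaled length of the geodesic, the empirical distribution of its passage times and the environment seen from its typical vertex converge in every direction. For these laws, this answers a question of Hammersley and Welsh and a question of Hoffman in every dimension. Nothing is assumed about the limit shape. The proof replaces the bounded boxes of the usual modification argument by arbitrarily wide slabs, which are inserted into the environment at a cost in probability that does not depend on their width.
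\end{abstract}

\section{Introduction}

\subsection{Settings}

Let $d\ge2$. The edges of $\Z^d$ carry i.i.d.\ passage times $T=(T(e))$ with law $\L$. Our standing assumption is that
\begin{equation}
\L \text{ has a log-concave density on } [0,\infty). \label{eq:lc}
\end{equation}
The density may vanish outside an interval. Examples are the exponential laws, the uniform laws and the Gamma laws with shape at least $1$. Such a law has no atom and has an exponential moment.

We write $\|\cdot\|$ for the $\ell^1$ norm and $B(r)$ for the closed ball of radius $r$ around $0$. A path $\pi=(x_0,\dots,x_k)$ has length $|\pi|=k$ and displacement $\Delta\pi=x_k-x_0$. Its passage time $T(\pi)$ is the sum of the times of its edges, counted with multiplicity. The infimum $t(x,y)$ of $T(\pi)$ over the paths from $x$ to $y$ is almost surely attained by a unique path, the geodesic $\gamma(x,y)$. The time constant $\mu$ is the norm such that $t(0,x)=\mu(x)+o(\|x\|)$ almost surely. By subadditivity, $\E\,t(0,x)\ge\mu(x)$. See \cite{ADH} for these facts.

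\subsection{Patterns and local observables}

Let $\theta_x$ denote the translation by $-x$, acting on paths and on environments. Following \cite{J1,J2}, a pattern $\mathfrak P$ consists of a box $\Lambda$, two vertices of its boundary, and an event depending on the edges of $\Lambda$. For a self-avoiding path $\pi$, the number $N^{\mathfrak P}(\pi)$ counts the $x$ such that $\theta_xT$ belongs to the event and $\theta_x\pi$ joins the two vertices inside $\Lambda$. We work with a larger class of counts.

\begin{definition}
A local observable of range $R\ge1$ is a bounded measurable function $f$ of the passage times in $B(R+1)$ and of a path $(x_{-R},\dots,x_R)$ with $x_0=0$. For a path $\pi=(x_0,\dots,x_k)$ we set
\[N^f(\pi)=\sum_{i=R}^{k-R} f\big(\theta_{x_i}T,(x_{i+j}-x_i)_{|j|\le R}\big).\]
\end{definition}

Up to a bounded error, the length $|\pi|$, the number of edges of $\pi$ with time in a given set, and $N^{\mathfrak P}(\pi)$ are all of the form $N^f(\pi)$.

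\subsection{Main result and applications}

\begin{theorem}\label{thm:main}
Let $d\ge2$, assume \eqref{eq:lc}, and let $f$ be a local observable. There is a continuous, positively homogeneous function $c_f:\R^d\to\R$ with the following property. For every $\eps>0$ there exist $\eta,\beta_1,\beta_2>0$ such that, for all $x\in\Z^d$,
\[\P\left(\begin{array}{c}\exists\text{ a self-avoiding path $\pi$ from $0$ to $x$ such that}\\ T(\pi)\le t(0,x)+\eta\|x\| \text{ and } |N^f(\pi)-c_f(x)|>\eps\|x\|\end{array}\right)\le\beta_1\e^{-\beta_2\|x\|}.\]
\end{theorem}

Our starting point is the following lower bound, which we quote only under \eqref{eq:lc}. In this case a pattern is valid if its event has positive probability and, when $\L$ has bounded support, its two vertices lie on different faces of $\Lambda$.

\begin{known}[Jacquet \cite{J1,J2}]
For every valid pattern there exist $\alpha,\beta_1,\beta_2>0$ such that, for all $x$, we have $\P(N^{\mathfrak P}(\gamma(0,x))<\alpha\|x\|)\le\beta_1\e^{-\beta_2\|x\|}$.
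\end{known}

Theorem \ref{thm:main} shows that every pattern has an asymptotic frequency in every direction. By Jacquet's theorem, this frequency is positive for valid patterns. His theorem also allows atoms and infinite times, which we do not treat. Some restriction is needed for a law of large numbers: with a subcritical atom at $0$, the shortest and the longest geodesic differ by a linear number of edges \cite{KRS}.

\paragraph*{The length of geodesics and the environment seen from them.}
The problem of the convergence of $|\gamma(0,nx)|/n$ goes back to Hammersley and Welsh \cite[Section 8.2]{HW}. Hoffman asked whether the empirical distribution of the passage times along the geodesic converges; see \cite[Chapter 1]{Bates} for both questions. Below, $c_1$ is the function associated with the constant observable $1$.

\begin{cor}\label{cor:env}
Assume \eqref{eq:lc}. Almost surely, for every unit vector $v$ and every sequence $(x_n)$ with $\|x_n\|\to\infty$ and $x_n/\|x_n\|\to v$, the geodesics $\gamma=\gamma(0,x_n)$ satisfy the following.
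\begin{enumerate}[label=(\roman*)]
\item The ratio $|\gamma|/\|x_n\|$ converges to $c_1(v)$.
\item The measure $|\gamma|^{-1}\sum_{e\in\gamma}\delta_{T(e)}$ converges weakly to a deterministic law, which depends only on $v$ and is absolutely continuous with respect to $\L$.
\item The empirical law of $(\theta_zT,\theta_z\gamma)$, $z\in\gamma$, converges locally weakly to a deterministic law $\mathbb Q_v$ on pairs made of an environment and a bi-infinite path through $0$.
\end{enumerate}
\end{cor}

This applies in particular to the initial segments of any infinite geodesic from $0$ with an asymptotic direction. Now let $\mu^{(b)}$ be the time constant of the passage times $T(e)+b$.

\begin{cor}\label{cor:shift}
Assume \eqref{eq:lc}. For every $v$, the function $b\mapsto\mu^{(b)}(v)$ is continuously differentiable on $[0,\infty)$.
\end{cor}

This function is concave, and Hammersley and Welsh deduced that the rescaled length converges for all but countably many shifts $b$. Krishnan, Rassoul-Agha and Sepp\"al\"ainen \cite{KRS} developed this duality, and showed that corners do occur for laws with atoms. Bates \cite{Bates} obtained the convergence of the length and of the empirical distribution for dense families of laws. These results rest on generic differentiability, so they do not apply to a prescribed continuous law such as the exponential one. Martin, Sly and Zhang \cite{MSZ} proved the convergence of the environment for planar exponential last-passage percolation, which is exactly solvable. The recent work \cite{OAI} proves a different kind of regularity: the limit shape of planar exponential first-passage percolation is differentiable and strictly convex. We use none of these results.

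\subsection{Sketch of the proof}

\paragraph*{General idea.}
As in \cite{HW,KRS,Bates}, we add $\lambda N^f$ to the passage time, and we must rule out a corner of the time constant at $\lambda=0$. A corner would produce two kinds of optimal paths, for $\lambda\downarrow0$ and for $\lambda\uparrow0$. On almost all their long subpaths, the averages of $f$ would be close to two different numbers. We show that both kinds can be forced through the same long path, with a probability that does not decay with its length.

\paragraph*{Inserting a highway.}
The modification arguments of \cite{vdBK,AV,J1,J2} prescribe each edge of a box, which is too costly in a large box. Instead, we cut the environment along a hyperplane, pull the two halves apart, and insert a slab. If the slab is i.i.d., so is the new environment. On average, a typical slab therefore cannot offer a large saving. We then condition the slab to contain a geodesic which does offer one, and call it a highway. By the Harris inequality, the edges off the highway are slower than typical, so the optimal path has to take the highway.

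\paragraph*{Seeds.}
A highway is built from a seed. This is a region which, with probability bounded below, contains a saving much larger than the cost of reaching it. To find seeds, we examine a sequence of lengths $L$ with tolerances of order $L^{1/m}$. At the first level where fluctuations exceed the tolerance, all lower levels are under control, and this bounds the cost of access. The concavity of passage times as functions of the environment then amplifies the fluctuation by any constant factor.

\paragraph*{Existence of such a level.}
If the tolerance were never exceeded, the time accumulated along an optimal path would stay in a narrow band around a linear function. A function confined to a narrow band has very few places where it makes a step that is visible at most scales. But two highways pin the optimal path, and a third one between them creates such a step. This happens too often.

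\paragraph*{Earlier ideas.}
Measuring times relative to a supporting linear form, and cutting paths into pieces to which the BK inequality applies, come from Kesten \cite{Kesten} and Alexander \cite{Alexander}. Multiscale control of the endpoints appears in \cite{BSS,OAI}. Geodesics are forced through shortcuts by Gwynne and Miller \cite{GM} in another model. Our amplification lemma is a rough analogue of Ehrhard's inequality \cite{Borell}. Splitting a path by a necklace theorem is an idea of Burago \cite{Burago}.

\subsection{Organization of the proof of Theorem \ref{thm:main}}\label{sec:org}

\paragraph*{Perturbed passage times.}
Call $f$ \emph{regular} if $|f|\le1$ and there is $\delta\in(0,1)$ such that $f=0$ whenever an edge of $B(R+1)$ has time less than $\delta$. The $i$-th term of $N^f$ is then at most $T(\{x_i,x_{i+1}\})/\delta$ in absolute value. For $|\lambda|\le\lambda_0\le\delta/(4R+3)$, set
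\[T_\lambda(\pi)=T(\pi)+\lambda N^f(\pi).\]
We have $T/2\le T_\lambda\le3T/2$, and $T_\lambda$ is additive under concatenation up to an error of at most $2R|\lambda|\le1$. Erasing a loop does not increase $T_\lambda$. Indeed, if all the edges of the loop have time less than $\delta$, then $N^f$ does not change. Otherwise it changes by at most $(4R+3)/\delta$ times the time of the loop.

Let $t_\lambda(x,y)$ be the infimum of $T_\lambda$ over the paths from $x$ to $y$. The subadditive ergodic theorem, applied to $t_\lambda+1$, gives a time constant $\mu_\lambda$. It is sublinear in $x$, concave in $\lambda$, and satisfies $|\mu_\lambda-\mu|\le|\lambda|\mu/\delta$.

\paragraph*{Supporting form and height.}
Fix a linear form $\rho\le\mu$ which equals $\mu$ at some nonzero vector. By the symmetries of $\Z^d$, we may assume that its coefficients satisfy $\rho_1\ge\dots\ge\rho_d\ge0$. Let $k$ be the number of coefficients equal to $\rho_1$, and define the \emph{height} $h(x)=x_1+\dots+x_k$.

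If $\rho(x)=\mu(x)$, no signed permutation of the coordinates of $x$ increases $\rho(x)$. This forces $x_i\ge0$ for $i\le k$ and $x_i\ge|x_j|$ for $i\le k<j$. Hence $h(x)>0$ unless $x=0$. By compactness, there is $c>0$ such that
\begin{equation}
\mu(x)-\rho(x)\ge c\|x\|\quad\text{whenever } h(x)\le c\|x\|. \label{eq:cone}
\end{equation}
Define
\[F(\lambda)=\min\{\mu_\lambda(x)-\rho(x): x\in\R^d,\ h(x)=1\}.\]
After reducing $\lambda_0$, \eqref{eq:cone} shows that $F$ is finite and concave, that $F(\lambda)=O(\lambda)$, and that
\begin{equation}
\mu_\lambda(x)-\rho(x)\ge F(\lambda)h(x)\quad\text{for all }x\in\R^d. \label{eq:F}
\end{equation}

\begin{prop}\label{prop:main}
For every such $\rho$ and every regular $f$, the function $F$ is differentiable at $0$.
\end{prop}

Section \ref{sec:proof} is devoted to this proposition. The theorem and its corollaries are deduced in Section \ref{sec:appl}. The appendices contain the proof of a concavity lemma and some coarse-graining estimates.

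\subsection{Some tools and notations}

The letters $c,C$ denote positive constants which may change from line to line. We write $[x]$ for the coordinatewise integer part of $x\in\R^d$, $\mathbf e_1$ for the first basis vector, and $t_{\min}$ for the minimum of the support of $\L$. An edge belongs to a set of vertices if both its endpoints do. Besides the Harris and BK inequalities, we use the following facts.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} For each $\eps>0$ there are $c,C$ such that $\P(|t(0,x)-\mu(x)|>\eps\|x\|)\le C\e^{-c\|x\|}$. See \cite[Section 8]{Talagrand} and \cite[Chapter 3]{ADH}.
\item\label{T2} With probability at least $1-C\e^{-cn}$, every self-avoiding path from $0$ with at least $n$ edges has time at least $cn$ \cite[Proposition 5.8]{Kesten}. Applied to $T-t_{\min}$, this gives $\mu(x)>t_{\min}\|x\|$ for $x\ne0$. Conversely, by a union bound, for $r\ge C$ and with probability at least $1-\e^{-crn}$, every self-avoiding path from $0$ with at most $n$ edges has time at most $rn$.
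\item\label{T3} Let $(Y_x)_{x\in\Z^d}$ be nonnegative and $k$-dependent, with $\E\e^{tY_x}\le2$. With probability at least $1-\e^{-n}$, the sum of the $Y_x$ over any connected set of at most $n$ vertices containing $0$ is at most $C_kn/t$. This follows from H\"older's inequality and a union bound. In particular, a local event of small enough probability occurs at no more than $\eps n$ vertices of any such set.
\item\label{T4} For every path $\pi$ and $\theta\in[0,1]$, there are $2d$ subpaths, possibly reduced to a vertex, whose displacements add up to $\theta\Delta\pi$ with an error of at most $4d$. Indeed, given $k$ finite nonatomic measures on an interval, some union of at most $k$ intervals has a fraction $\theta$ of each of them \cite{SW}. Apply this to the time spent moving in each of the $2d$ directions.
\end{enumerate}

Apart from the absence of atoms and the exponential moment, \eqref{eq:lc} is used only through the next lemma, proved in Appendix \ref{app:concave}.

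\begin{lemma}\label{lem:concave}
Let $Y=\inf_\pi(T(\pi)+a_\pi)$, where $\pi$ ranges over a deterministic family of self-avoiding paths and the $a_\pi$ are constants. Let $s>0$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $Y$ is integrable, that $\E Y\ge0$, and that $\P(Y>s)\le\e^{-k}$ for some $k\ge2$. Then $\P(Y>rs)\le\e^{-rk/2}$ for all $r\ge1$. In particular $\|Y^+\|_{L^k}\le Cs$.
\item Suppose that the family is finite, and that $\P(Y\le t)$ and $\P(Y\ge t+s)$ are both at least $\e^{-J}$, where $J\ge1$. Then, for all $k\ge1$,
\[\P(Y\le t-ks+Ck^2J)\ge\e^{-Ck^2J}.\]
\end{enumerate}
The constant $C$ depends only on $\L$.
\end{lemma}

\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}

In this section, $c$ and $C$ depend only on $d$, $\L$, $\rho$ and on previously fixed constants. Dependence on $f$ is shown by a subscript. We fix $v$ with $\mu(v)=\rho(v)$ and $h(v)=1$.

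\subsection{Settings for the proof}

\subsubsection{Slabs and optimal crossings}

The \emph{excess} and the \emph{cost} of a path are, respectively,
\[X(\pi)=T(\pi)-\rho(\Delta\pi)\qquad\text{and}\qquad X_\lambda(\pi)=T_\lambda(\pi)-\rho(\Delta\pi).\]
We put $X(x,y)=t(x,y)-\rho(y-x)$, so that $\E X(x,y)\ge0$. We write $X^S(x,y)$ when the paths are restricted to a set $S$ of edges. By \eqref{eq:cone} and \ref{T1},
\begin{equation}
\P(X(0,x)\le c\|x\|)\le C\e^{-c\|x\|}\quad\text{whenever }h(x)\le c\|x\|. \label{eq:back}
\end{equation}
Summing over $\|x\|\ge Cn$, we get
\begin{equation}
\P\big(\exists\,\pi\text{ from $0$ with } h(\Delta\pi)\le n,\ X(\pi)\le n,\ T(\pi)>Cn\big)\le C\e^{-cn}. \label{eq:time}
\end{equation}

The slab $S(a,a')$ is the set of edges whose higher endpoint has height in $(a,a']$. Two vertices $x,y$ with heights in $[a,a']$ are joined in this slab by a path with at most $C\|x-y\|$ edges. Let $Z_n$ be the minimal cost of a path in $S(0,n)$ from $0$ to height $n$. The \emph{optimal crossing} $\gamma_n$ is a self-avoiding minimizer, chosen by a fixed rule. It is almost surely unique if $\lambda=0$.

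We also need a version of $Z_{a+b}$ which splits at height $a$. Consider the paths made of a path in $S(0,a)$ from $0$ to a vertex $x$ of height $a$, followed by a path in $S(a,a+b)$ to height $a+b$. In their cost, replace the term $\lambda f$ by its upper bound $|\lambda|T(\{x_i,x_{i+1}\})/\delta$ at every step $i$ with $|h(x_i)-a|\le R+1$. Let $Z_{a,b}$ be the resulting infimum. Then
\[Z_{a+b}\le Z_{a,b}=\inf_{h(x)=a}\big(Z^-(x)+Z^+(x)\big),\]
where $Z^-$ depends only on $S(-\infty,a)$ and $Z^+$ only on $S(a,\infty)$.

The following estimates are proved in Appendix \ref{app:coarse}. A \emph{family} of subpaths always consists of edge-disjoint subpaths. We denote by $\phi_+$ and $\phi_-$ the right and left derivatives of $F$ at $0$.

\begin{lemma}\label{lem:soft}
Let $f$ be regular, let $\lambda_0$ be small enough, and let $|\lambda|\le\lambda_0$.
\begin{enumerate}[label=(\alph*)]
\item For each $M$, the maximum of $|t_\lambda(x,y)-\mu_\lambda(y-x)|/n$ over $x,y\in B(Mn)$ tends to $0$ in probability. The same holds for paths restricted to $S(0,n)$ and endpoints with heights in $[0,n]$. Moreover, $Z_n/n\to F(\lambda)$ in $L^1$, $\P(|\gamma_n|\le C_fn)\to1$, and
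\[\limsup_{n\to\infty}\ \frac1n\max_{n\le a,b\le3n}|\E Z_{a,b}|\le C_f|\lambda|.\]
If $\lambda=0$, then $0\le\E Z_{a+b}\le\E Z_{a,b}\le\E Z_a+\E Z_b$.
\item Let $\eps,M>0$ and $|\lambda'|\le\lambda_0$. There is $r$, not depending on $\lambda$, such that the following holds outside an event of exponentially small probability in $n$. Let $\gamma$ be a self-avoiding path from $0$ with at most $Mn$ edges, which minimizes $T_\lambda$ between its endpoints in $\Z^d$ or in a slab. Then every family $\cF$ of at most $n/r$ subpaths of $\gamma$ satisfies
\[\sum_{\pi\in\cF}\big(T_{\lambda'}(\pi)-\mu_{\lambda'}(\Delta\pi)\big)\ge-\eps n.\]
\item There is $s_f$ such that, for $|\lambda|$ small enough and $n\ge n_0(f,\lambda)$,
\[\frac1n\sum_{a=1}^{n-1}\P(Z_{a,n-a}>Z_n+s_f)\le10^{-3}.\]
\item For each $\eps>0$ there is $r$ such that the following holds when $\pm\lambda>0$ is small enough. With probability tending to $1$, every family $\cF$ of at most $n/r$ subpaths of $\gamma_n$ satisfies
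\[\Big|\sum_{\pi\in\cF}\big(N^f(\pi)-\phi_\pm h(\Delta\pi)\big)\Big|\le\eps n.\]
\end{enumerate}
\end{lemma}

\subsubsection{Seeds and highways}

\begin{definition}
Let $w\in\Z^d$ have height $\ell\ge1$, let $D\subset\Z^d$ and let $s>0$. We call $(w,D,s)$ a $(C_0,K,p)$-seed if the following three conditions hold.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The set $D\cup\{w\}$ is contained in $B(C_0\ell)$, and $0<h<\ell$ on $D$.
\item\label{S2} With probability at least $1-10^{-4}$, we have $X^{S(0,\ell)}(0,z)\le s$ and $X^{S(0,\ell)}(z,w)\le s$ for all $z\in D$.
\item\label{S3} With probability at least $p>0$, the set $D$ contains a path with excess at most $-Ks$.
\end{enumerate}
\end{definition}

Consider a seed and two integers $n_1\ge2$ and $n_2>n_1+1$, to be chosen. Put $w^*=6n_2w$ and $\ell^*=6n_2\ell$. Divide $S(0,\ell^*)$ into three consecutive slabs $R_1,R_2,R_3$ of equal width, and set
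\[o_i=(2i-1)n_2w,\qquad Q_i'=o_i+D,\qquad Q_i''=o_i+n_1w+D,\qquad Q_i=Q_i'\cup Q_i''.\]
Let $Q=Q_1\cup Q_2\cup Q_3$. Let $\zeta_i$ be the geodesic in $R_i$ from $o_i$ to $o_i+(n_1+1)w$. The \emph{prefix} and the \emph{suffix} at a vertex $z$ of $\zeta_i$ are the excesses of the parts of $\zeta_i$ before and after $z$.

We say that $\zeta_i$ is a \emph{highway}, and denote this event by $\cH_i$, if:
\begin{itemize}
\item $X(\zeta_i)\le-Ks/2$;
\item at each vertex of $\zeta_i\cap Q_i'$, the prefix is at most $s$ and the suffix is at most $-Ks/2$;
\item at each vertex of $\zeta_i\cap Q_i''$, the prefix is at most $-Ks/2$ and the suffix is at most $s$.
\end{itemize}
The \emph{core} $\sigma_i$, when it exists, is the subpath of $\zeta_i$ which ends at its first visit to $Q_i''$ and starts at its last previous visit to $Q_i'$. Note that $h(\Delta\sigma_i)\ge\ell$.

Let $\omega$ be an i.i.d.\ environment on $S(0,\ell^*)$. Call $i$ \emph{favorable} if the conditional probability of $\cH_i$, given the edges outside $Q$, is at least $p^2/2$. For each favorable $i$, independently, draw new times for the edges of $Q_i$ from their conditional law given $\cH_i$ and the edges outside $Q$. For $I\subset\{1,2,3\}$, let $\omega^I$ be obtained from $\omega$ by using these new times for the favorable $i\in I$. The law of $\omega^I$ has density at most $1/p_*$ with respect to that of $\omega$, where
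\[p_*=(p^2/2)^3.\]

\subsubsection{Insertion of a slab}

Let $n\ge\ell^*$. Let $(a,b)$ be uniform on $\{n,\dots,2n-1\}^2$ and let $T^0$ be an i.i.d.\ environment, these being independent of each other and of the $\omega^I$. Put $Z^0=Z_{a,b}(T^0)$. Choose, as a function of $(a,b,T^0)$, a vertex $x^*$ of height $a$ such that $Z^-(x^*)+Z^+(x^*)\le Z^0+1$.

We define an environment $T^I$ as follows:
\begin{itemize}
\item on $S(-\infty,a)$, it is $T^0$;
\item on $S(a,a+\ell^*)$, it is $\omega^I$ translated by $x^*$;
\item on $S(a+\ell^*,\infty)$, it is the restriction of $T^0$ to $S(a,\infty)$, translated by $w^*$.
\end{itemize}
We keep the names $Q_i,\zeta_i,\sigma_i$ for the translated objects. Let $\bar n=a+\ell^*+b$, let $\gamma^I$ be the optimal crossing $\gamma_{\bar n}$ in $T^I$, and let $Z^I$ be its cost.

The translation $w^*$ is deterministic, and the translation of an independent i.i.d.\ slab by $x^*$ does not change its conditional law. So, given $(a,b)$, the environment $T^\emptyset$ is i.i.d., and the law of $T^I$ is at most $\P/p_*$. Since $\bar n$ takes at most $2n$ values, all in $[2n,5n]$, any events $E(j,k)$ satisfy
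\begin{equation}
\P\big(T^I\in E(a,\bar n)\big)\le\frac{10}{p_*}\max_{2n\le k\le5n}\frac1k\sum_{j=n}^{k-n-\ell^*}\P(E(j,k)). \label{eq:transfer}
\end{equation}
For an i.i.d.\ slab, the factor $1/p_*$ can be omitted.

\subsection{Proof}

\subsubsection{Reduction}

The proposition follows from two lemmas.

\begin{lemma}\label{lem:insert}
Given $C_0$, one can choose $n_1$, $n_2$ and $K$ with the following property. Let $f$ be regular, and consider a $(C_0,K,p)$-seed with $s$ larger than a constant depending on $f$. Let $|\lambda|$ be smaller than a constant depending on $f$ and on the seed. Let $n\ge\max(\ell^*,n_0(f,\lambda))$ satisfy
\begin{equation}
\max_{n\le a,b\le3n}|\E Z_{a,b}|\le sn/\ell^*. \label{eq:flat}
\end{equation}
Then, for each $I$, the following hold together with probability at least $0.9$.
\begin{enumerate}[label=(\roman*)]
\item For all $i\in I$, the event $\cH_i$ occurs in $\omega^I$, the core $\sigma_i$ exists, and $\sigma_i$ is a subpath of $\gamma^I$.
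\item We have $|Z^I-Z^0-\sum_{i\in I}X(\zeta_i)|\le Ks/8$.
\item For $1\le i<j\le3$, the path $\gamma^I$ does not visit $Q_i$ after visiting $Q_j$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:seeds}
There exist $C_0$ and $p>0$ such that, with $K$ given by Lemma \ref{lem:insert}, there are $(C_0,K,p)$-seeds with arbitrarily large $s$.
\end{lemma}

By \ref{S1} and \ref{S3} we have $Ks\le C\ell$, so $\ell$ is large when $s$ is.

\begin{proof}[Proof of Proposition \ref{prop:main} using Lemmas \ref{lem:insert} and \ref{lem:seeds}]
Let $\eps>0$ and put $\eps'=\eps p_*/(1200n_2)$. Let $r$ be given by Lemma \ref{lem:soft}(d) for $\eps'$. Choose a seed with $s$ large enough for Lemma \ref{lem:insert} and with $\ell\ge\max(r,R+1)$. Take $I=\{2\}$. When the core exists, the ratio
\[\psi=N^f(\sigma_2)/h(\Delta\sigma_2)\]
is a function of $\omega^I$ alone. In particular, it does not depend on $\lambda$.

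Take $\lambda>0$ small, and then $n$ large. By Lemma \ref{lem:soft}(a), condition \eqref{eq:flat} holds. Let $E(j,k)$ be the event that $\gamma_k$ has a subpath $\pi$ in $S(j,j+\ell^*)$ with $|N^f(\pi)-\phi_+h(\Delta\pi)|>\eps\ell$. Suppose that $E(j,k)$ occurs for $\alpha k$ of the values of $j$ in \eqref{eq:transfer}. At least $\alpha k/(2\ell^*)$ of them share their residue modulo $\ell^*$ and the sign of the deviation. The corresponding subpaths form a family with at most $k/\ell^*$ members. On the event of Lemma \ref{lem:soft}(d), this gives $\alpha\le12n_2\eps'/\eps=p_*/100$.

By \eqref{eq:transfer}, we get $\P(T^I\in E(a,\bar n))\le0.2$ for large $n$. With Lemma \ref{lem:insert}(i), it follows that $|\psi-\phi_+|\le\eps$ with probability at least $0.7$. Taking $\lambda<0$ shows that $|\psi-\phi_-|\le\eps$ with probability at least $0.7$. These two events intersect, so $|\phi_+-\phi_-|\le2\eps$.
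\end{proof}

\subsubsection{Proof of Lemma \ref{lem:insert}: consequences of the insertion}

We choose $n_1$, then $n_2$, then $K$. The constants of Step 1 do not depend on $n_1$ and $n_2$. Those of the later steps may depend on them, but not on $K$.

\paragraph*{Step 1: the highways.}
By \ref{S2} and Lemma \ref{lem:concave}(i),
\begin{equation}
\E\big[X^{S(0,\ell)}(0,w)^+\big]\le Cs. \label{eq:mean}
\end{equation}
For $K$ large, we thus have $s\le\ell$ and $\rho(w)\ge\mu(w)-Cs\ge c\ell$.

Let $\mathcal C_i$ be the intersection of the translates by $o_i$ and by $o_i+n_1w$ of the event in \ref{S2}, and of the event $X^{R_i}(o_i+w,o_i+n_1w)\le Cn_1s$. By \eqref{eq:mean}, we can arrange that $\P(\mathcal C_i)\ge1-3\cdot10^{-4}$. Suppose that $\mathcal C_i$ holds, and that $Q_i'$ and $Q_i''$ both contain a path with excess at most $-Ks$. Prefixes and suffixes are minimal excesses in $R_i$, so concatenating these paths shows that $\cH_i$ holds when $K\ge Cn_1$. All these events are decreasing. By the Harris inequality, $i$ is favorable as soon as $\mathcal C_i$ has conditional probability at least $1/2$. So the three indices are favorable with probability at least $0.998$.

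By \ref{T2}, with probability at least $0.999$ for large $\ell$, the following holds. Every self-avoiding path in the inserted slab which starts in $Q\cup\{o_1,o_2,o_3\}$, has no edge in $Q$, and has $k\ge\ell$ edges, takes time at least $ck$. This has two consequences when $\cH_i$ holds.

First, $\zeta_i$ reaches each of its vertices in $Q_i'$ within time $C\ell$, and needs time at least $c(n_1-1)\ell$ to reach $Q_i''$. For $n_1$ large, \emph{all visits of $\zeta_i$ to $Q_i'$ precede all its visits to $Q_i''$}.

Second, $T(\zeta_i)\le Cn_1\ell$, while a path from $Q_i$ needs time at least $c(n_2-n_1-1)\ell$ to leave $R_i$. For $n_2$ large and $\lambda=0$, it follows that \emph{$\gamma^I$ follows $\zeta_i$, in one direction or the other, between any two vertices of $\zeta_i\cap Q_i$ that it visits}. If $\lambda\ne0$, the time of such a portion of $\gamma^I$ exceeds that of the portion of $\zeta_i$ by at most $C_f|\lambda|n_1\ell$. Almost surely, each of these finitely many portions of $\zeta_i$ beats all other paths in $R_i$ by a positive amount, which depends only on $\omega^I$. So the same conclusion holds outside an event of probability $0.001$ if $|\lambda|$ is small.

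We also take $n_2$ large enough compared with $n_1$ for the last paragraph of Step 4.

\paragraph*{Step 2: comparison with an i.i.d.\ slab.}
Let $i\in I$ be favorable. Condition on the edges outside $Q$, on the path $\zeta_i$ of $\omega^I$, and on the times of its edges. These data determine $\cH_i$. The event that a given path is the geodesic is increasing in the times of the other edges. By the Harris inequality, the times in $Q_i\setminus\zeta_i$ therefore dominate i.i.d.\ times.

We can thus construct times on all of $Q_i$ which are i.i.d.\ given these data, and which are at most those of $\omega^I$ off $\zeta_i$. Do this independently for each favorable $i\in I$, and leave the other edges unchanged. The resulting slab $\tilde\omega$ is i.i.d. Let $\tilde T$ be the i.i.d.\ environment obtained by inserting it.

\paragraph*{Step 3: an i.i.d.\ slab offers no large saving.}
Let $V$ be the sum, over $0\le k<6n_2$, of the positive parts of $X^{S(k\ell,(k+1)\ell)}(kw,(k+1)w)$ in $\tilde\omega$. By \eqref{eq:mean}, $\E V\le Cs$. Concatenating these crossings joins $x^*$ to $x^*+w^*$ in time at most $V+C\ell$. Hence, for small $|\lambda|$,
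\[Z^0+2V+2-Z_{a+\ell^*,b}(\tilde T)\ge0.\]
The average of $\E Z_{a,b}-\E Z_{a+\ell^*,b}$ over $a$ is telescopic, and it is at most $2s$ by \eqref{eq:flat}. So this nonnegative variable has mean at most $Cs$. We apply Markov's inequality, and then Lemma \ref{lem:soft}(c) with \eqref{eq:transfer}. With probability at least $0.95$, we obtain
\[Z_{\bar n}(\tilde T)\ge Z^0-Cs,\qquad V\le Cs,\]
and the event of \ref{S2} holds in $\tilde\omega$ around each of the six translates of $D$.

Write $Z^\pm=Z^\pm(x^*)$. On this event, in $\tilde T$, every vertex of $Q$ can be reached from $0$ at cost at most $Z^-+Cs$, and can be joined to height $\bar n$ at cost at most $Z^++Cs$.

Call a self-avoiding path in $S(0,\bar n)$ \emph{free} if, for each $i\in I$, it uses no edge of $\zeta_i$ lying in $Q_i$. Its time in $T^I$ is at least its time in $\tilde T$. The number of terms of $N^f$ which differ in the two environments is bounded in terms of $Q$ and $R$. So, for small $|\lambda|$, its cost in $T^I$ is at least its cost in $\tilde T$ minus $1$. Completing it into a crossing in $\tilde T$, we see that its cost in $T^I$ is at least
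\begin{equation}
\begin{cases}
Z^--Cs&\text{if it goes from $0$ to $Q$,}\\
-Cs&\text{if it goes from $Q$ to $Q$,}\\
Z^+-Cs&\text{if it goes from $Q$ to height $\bar n$,}\\
Z^-+Z^+-Cs&\text{if it goes from $0$ to height $\bar n$.}
\end{cases}\label{eq:free}
\end{equation}

\paragraph*{Step 4: the optimal crossing takes the highways.}
We work on the events of Steps 1 and 3. Cross the inserted slab by the highways $\zeta_i$, $i\in I$, and elsewhere by the crossings which define $V$. The latter use only edges where $\omega^I=\tilde\omega$. This gives
\begin{equation}
Z^I\le Z^0+Cs+\sum_{i\in I}X(\zeta_i). \label{eq:upper}
\end{equation}
Let $\pi_i$ be the portion of $\gamma^I$ between its first and last visits to the vertices of $\zeta_i\cap Q_i$. If there is no such visit, put $X(\pi_i)=0$. By Step 1, $\pi_i$ follows $\zeta_i$. The rest of $\gamma^I$ consists of at most four free paths. By \eqref{eq:free},
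\begin{equation}
Z^I\ge Z^0-Cs+\sum_{i\in I}X(\pi_i). \label{eq:lower}
\end{equation}

Suppose that $\pi_i$ goes from $z$ to $z'$. Since $\zeta_i$ is a geodesic, $X(\zeta_i)$ is at most the sum of the prefix at $z$, of $X(\pi_i)$, and of the suffix at $z'$. Hence $X(\pi_i)-X(\zeta_i)\ge-2s$. Moreover, this difference is at least $Ks/2-s$ unless $z\in Q_i'$ and $z'\in Q_i''$. If there is no visit, it is at least $Ks/2$. By \eqref{eq:upper} and \eqref{eq:lower}, the sum of these differences is at most $Cs$. For $K$ large, each $\pi_i$ therefore goes from $Q_i'$ to $Q_i''$, and it contains $\sigma_i$ by Step 1. This proves (i) and (ii).

Finally, suppose that $\gamma^I$ goes from $z'\in Q_j$ to $z\in Q_i$, with $i<j$. This portion has cost at least $\rho(z'-z)\ge cn_2\ell-C'n_1\ell$, where $c$ and $C'$ do not depend on $n_2$. The rest of $\gamma^I$ is made of a bounded number of free paths as in \eqref{eq:free}, and of at most four portions of the $\pi_k$ with both ends in $Q_k$. Each of the latter has cost at least $-C'n_1\ell$. Thus
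\[Z^I\ge Z^0+cn_2\ell-5C'n_1\ell-Cs.\]
This contradicts \eqref{eq:upper} if $n_2$, and then $K$, are large. This proves (iii). \qed

\subsubsection{Proof of Lemma \ref{lem:seeds}: good levels}

Until the end of Section \ref{sec:proof}, we take $f=0$ and $\lambda=0$. We shall fix, in this order, constants $A$, $C_0$, $(n_1,n_2,K)$, $C_1$, $C_2$, and finally a large integer $m$. \emph{No constant depends on $m$, or on the parameters $q$ and $j$ below.}

For $x\in\R^d$, let $\kappa(x)=\|X(0,[x])^+\|_{L^m}$. We have
\begin{equation}
\kappa(x+y)\le\kappa(x)+\kappa(y)+Cm,\qquad \mu(x)-\rho(x)-C\le\kappa(x)\le C(\|x\|+m). \label{eq:kappa}
\end{equation}
By Lemma \ref{lem:concave}(i) and Markov's inequality, for $x\in\Z^d$ and $r\ge1$,
\begin{equation}
\P(X(0,x)>s)\le\e^{-m}\ \Rightarrow\ \kappa(x)\le Cs,\qquad \kappa(x)\le s\ \Rightarrow\ \P(X(0,x)>3rs)\le\e^{-rm/2}. \label{eq:tail}
\end{equation}

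\paragraph*{Levels.}
Fix a \emph{base} $q\ge C_1m$. Level $j\ge0$ has length and tolerance
\[L_j=2^jq,\qquad s_j=2^{j/m}q.\]
Note that $\max(m,\log L_j)\le s_j\le L_j$. Let $W_j$ be the set of $x\in\R^d$ for which there is a segment $[z,z+x]\subset B(AL_j)$ on which $\kappa\le As_j$. Let $P_j$ be its closed convex hull. The bodies $P_j$ are symmetric and increasing. For $A$ large, they satisfy
\[B(q)\subset B(cAq)\subset P_j\subset B(2AL_j),\]
with $c$ not depending on $A$.

Choose $x_1,\dots,x_d\in W_j$ whose determinant is at least half the supremum of such determinants. By Cramer's rule, $P_j\subset\{\sum\theta_ix_i:|\theta_i|\le2\}$. Adding the $d$ corresponding segments, each dilated by $4$, and using \eqref{eq:kappa}, we find $z_j\in\Z^d$ such that
\begin{equation}
\|z_j\|\le CL_j\qquad\text{and}\qquad\kappa\le Cs_j\ \text{ on } z_j+P_j. \label{eq:center}
\end{equation}

A self-avoiding path $\pi$ starting at $x$ is \emph{exceptional} at level $j$ if:
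\begin{itemize}
\item it lies in $x+2P_j$, its time is at most $L_j$, and all its subpaths have excess at most $2s_j$;
\item $X(\pi)\le-s_j$ or $\Delta\pi\notin P_j$.
\end{itemize}
This is a decreasing event of the edges of $\pi$. Level $j$ is \emph{good} if the probability that some exceptional path starts in $P_j$ is at most $\e^{-m}$. Otherwise it is \emph{bad}. For $A$ large, \ref{T1} and \ref{T2} bound this probability at level $0$ by $Cq^{2d}\e^{-cq}$. So level $0$ is good if $C_1$ is large.

\begin{lemma}\label{lem:good}
Suppose that level $j$ is good, and write $L,s,P$ for $L_j,s_j,P_j$.
\begin{enumerate}[label=(\roman*)]
\item Let $r\ge1$. With probability at least $1-\e^{-rm}$, every self-avoiding path from $0$ with excess at most $rs$ and time at most $rL$ lies in $CrP$, and each of its subpaths $\pi$ satisfies $|X(\pi)|\le Crs$ and $h(\Delta\pi)\ge-Crs$.
\item We have $P_{j+1}\subset CP$.
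\item For each $M\ge1$ there is $w\in\Z^d$, with $h(w)\ge ML$ and $\|w\|\le C_ML$, such that the following holds. With probability at least $1-\e^{-m}$, there is a path from $0$ to $w$ in $S(0,h(w))$ all of whose subpaths have excess at most $C_Ms$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut a self-avoiding path from $0$ into successive pieces. End a piece as soon as its excess leaves $(-s,s]$, its time exceeds $L$, or its displacement leaves $P$. Each piece has excess at least $-2s$ and displacement in $2P$. Each piece but the last has excess greater than $s$, or has time greater than $L$, or is exceptional. If the path has $k$ pieces, of which $k'$ are exceptional, then adding the excesses gives
\begin{equation}
k\le X/s+3(T/L+k'+1), \label{eq:count}
\end{equation}
where $X$ and $T$ are the excess and the time of the path.

Take a maximal set of lattice points containing $0$ whose nonzero differences lie outside $P$. The corresponding translates of $P$ cover $\Z^d$. By comparing volumes, any translate of $4P$ contains at most $9^d$ of these points. So there are at most $9^{dk}$ sequences of translates to consider for the starting points of the pieces. The pieces are edge-disjoint. By the BK inequality, the probability that some path has $k$ pieces and $k'\ge k/10$ is at most $(2\cdot9^d)^k\e^{-mk/10}$. For $m$ large, the sum over $k\ge40r$ is at most $\e^{-2rm}$.

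Outside this event, \eqref{eq:count} gives $k\le Cr$ for the paths in the statement. They therefore lie in $CrP$, and their subpaths have excess at least $-Crs$. Applying this to the two complementary parts of a subpath bounds its excess from above by $Crs$.

Finally, let $C'$ be large. By \eqref{eq:back}, the probability that some $x,y\in CrP$ satisfy $h(y-x)\le-C'rs$ and $X(x,y)\le Crs$ is at most $(CrL)^{2d}\e^{-cC'rs}$. This is at most $\e^{-2rm}$, because $s\ge\max(m,\log L)$.

(ii) Let $z$ be an endpoint of one of the segments which define $W_{j+1}$. With probability at least $1/2$, the geodesic from $0$ to $[z]$ has excess at most $Cs$, and hence time at most $CL$. By (i), $z\in CP$.

(iii) With probability tending to $1$, the geodesic from $0$ to $[nv]$ has excess $o(n)$ and time at most $Cn$. Taking $r=Cn/L$ in (i) and letting $n\to\infty$ gives $Lv\in CP$. So $W_j$ contains a vector of norm at least $cL$, and there is $z$ with $cL\le\|z\|\le AL$ and $\kappa(z)\le As$. By \eqref{eq:cone} and \eqref{eq:kappa}, either $h(z)\ge cL$ or $L\le Cs$. In the second case, replace $z$ by $L\mathbf e_1$.

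A rounded multiple $w'$ of $z$ now satisfies $h(w')\ge ML$, $\|w'\|\le C_ML$ and $\kappa(w')\le C_Ms$. Apply \eqref{eq:tail} and (i) to the geodesic from $0$ to $w'$. With probability at least $1-2\e^{-2m}$, its subpaths have excess at most $C_Ms$, and its heights stay within $C_Ms$ of $[0,h(w')]$. Extend it at both ends by a straight segment parallel to $\mathbf e_1$, with $\lceil C_Ms\rceil+1$ edges. The times of these segments are controlled by \ref{T2}. A translation gives the statement.
\end{proof}

\begin{lemma}\label{lem:chain}
Suppose that all levels below $j$ are good. There is $y_j\in\Z^d$, with $\|y_j\|\le CL_j$, such that
\[\P\Big(\max_{x\in3P_j\cap\Z^d}X(x,y_j)>Cs_j\Big)\le\e^{-2m}.\]
The same bound holds for $X(-y_j,x)$.
\end{lemma}

\begin{proof}
Let $k_0=\lfloor j/m\rfloor+1$. Put $P^k=P_{j-km}$ for $0\le k<k_0$, and $P^{k_0}=B(q)$. By Lemma \ref{lem:good}(ii), $3P_j\subset C^{km}P^k$ for $1\le k\le k_0$. So we can assign to each lattice point $x\in3P_j$ a lattice point $x^k\in x+P^k$, in such a way that $x^k$ takes at most $\e^{Ckm}$ values. Put $x^0=0$, $y^k=4\sum_{k\le i<k_0}z_{j-im}$ and $y_j=y^0$. We travel from $x$ to $y_j$ through the points $x^k+y^k$, for $k=k_0,\dots,0$.

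The step from $x^{k+1}+y^{k+1}$ to $x^k+y^k$ has displacement in $4(z_{j-km}+P^k)$, where $\kappa\le C2^{-k}s_j$ by \eqref{eq:center}. There are at most $\e^{C(k+1)m}$ such steps. By \eqref{eq:tail}, they all have excess at most $C(k+1)2^{-k}s_j$, outside an event of probability $\e^{-3(k+1)m}$.

The first step, from $x$ to $x^{k_0}$, has length at most $q$, and there are at most $\e^{Ck_0m}(3q)^d$ such steps. By \ref{T2}, outside an event of probability $\e^{-3m}$, they all have excess at most $Ck_0q\le Cs_j$. Summing the bounds proves the first claim. The second follows by the symmetry $x\mapsto-x$.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:seeds}: a bad level gives a seed}

\begin{lemma}\label{lem:bad}
For $A$ large enough, there is $C_0$ such that the following holds for each $K$, if $C_1$ is large enough. If $j$ is the first bad level of a base $q\ge C_1m$, there is a $(C_0,K,\e^{-Cm})$-seed with $\ell\le CL_j$ and $s\ge s_j$.
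\end{lemma}

\begin{proof}
Write $L,P$ for $L_j,P_j$, put $u=s_j$, and let $D_0=3P\cap\Z^d$.

\emph{Cells.} There are a symmetric set $\Gamma\subset\Z^d$ containing $0$ and a point $y\in\Z^d\cap B(L)$ such that $D_0$ is covered by $\e^{Cm}$ lattice translates $x_i+\Gamma$, and
\begin{equation}
\P\Big(\max_{x\in\Gamma}X(x,y)>u/4\Big)=\P\Big(\max_{x\in\Gamma}X(-y,x)>u/4\Big)\le\e^{-2m}. \label{eq:cell}
\end{equation}
Indeed, let $k$ be a large constant integer. If $j\ge km$, take $\Gamma=P_{j-km}\cap\Z^d$ and $y=y_{j-km}$, and use Lemmas \ref{lem:good}(ii) and \ref{lem:chain}. Otherwise take $\Gamma=B(cq)\cap\Z^d$ with $c$ small and $y=0$, and use \ref{T2}.

Let $Y_{ii'}$ be the minimal excess of a path in $D_0$ from $x_i+\Gamma$ to $x_{i'}+\Gamma$. By \eqref{eq:cell},
\begin{equation}
\P\big(X(x_i-y,x_{i'}+y)>Y_{ii'}+u/2\big)\le2\e^{-2m}. \label{eq:round}
\end{equation}
Choose $J=Cm\ge2m$ such that the number of pairs $(i,i')$ is at most $\e^{J-m}/2$.

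\emph{A fluctuating pair.} We claim that, for some pair and some $t\le2u$,
\begin{equation}
\P(Y_{ii'}\le t)\ge\e^{-J}\qquad\text{and}\qquad\P(Y_{ii'}\ge t+u/2)\ge\e^{-J}. \label{eq:fluct}
\end{equation}
Suppose not. In the proof of this claim, the constants $C'$ do not depend on $A$.

By \eqref{eq:grunbaum} in Appendix \ref{app:concave}, $\P(X(x,x')\ge0)\ge1/\e$ for all $x,x'$. With \eqref{eq:round}, this gives $\P(Y_{ii'}\ge-u/2)\ge1/4$. Since \eqref{eq:fluct} fails for $t=-u$, every pair satisfies $\P(Y_{ii'}\le-u)<\e^{-J}$.

Call a pair \emph{likely} if $\P(Y_{ii'}\le2u)\ge\e^{-J}$. Since \eqref{eq:fluct} fails for $t=2u$, a likely pair satisfies $\P(Y_{ii'}\ge5u/2)<\e^{-J}$. By \eqref{eq:round} and \eqref{eq:tail}, $\kappa(x_{i'}-x_i+2y)\le C'u$. Similarly, \eqref{eq:cell} gives $\kappa\le C'u$ on $y+\Gamma$. Therefore
\begin{equation}
\kappa(\Delta\pi'+4y)\le C'u\quad\text{for every path $\pi'$ joining the two cells of a likely pair.} \label{eq:likely}
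\end{equation}

Level $j$ is bad. By the choice of $J$, there is thus an environment in which an exceptional path $\pi$ starts in $P$, no $Y_{ii'}$ is at most $-u$, and only likely pairs have $Y_{ii'}\le2u$. The path $\pi$ lies in $D_0$, so $X(\pi)>-u$, and hence $\Delta\pi\notin P$. All its subpaths have excess at most $2u$, so they satisfy \eqref{eq:likely}. By \ref{T4} and \eqref{eq:kappa},
\[\kappa(\theta\Delta\pi+8dy)\le C'u\quad\text{for all }\theta\in[0,1].\]
Moreover, $\rho(\Delta\pi)=T(\pi)-X(\pi)\le2L$. So \eqref{eq:kappa} and \eqref{eq:likely} give $\mu(\Delta\pi+4y)\le C'L$, and the above segment lies in $B(C'L)$. If $A\ge C'$, then $\Delta\pi\in W_j\subset P$. This contradiction proves the claim.

\emph{Access to $D_0$.} By Lemma \ref{lem:chain} and \ref{T2}, with probability at least $1-\e^{-m}$, every $z\in D_0$ is reached from $-y_j$, and is joined to $y_j$, by paths in $B(CL)$ with excess at most $Cu$. Let $w_1$ be given by Lemma \ref{lem:good}(iii) at level $j-1$, with $M$ a large constant. Set
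\[D=w_1+y_j+D_0,\qquad w=2w_1+2y_j,\qquad s=Cu.\]
We go from $0$ to $w_1$, then to $z\in D$, then to $w_1+2y_j$, and then to $w$. For $M$ large, these paths stay in $S(0,h(w))$. Thus \ref{S1} and \ref{S2} hold, with $C_0$ and $s/u\ge1$ not depending on $K$.

\emph{Amplification.} Apply Lemma \ref{lem:concave}(ii) to the pair in \eqref{eq:fluct}, with $k=2Ks/u+6$. With probability at least $\e^{-Ck^2J}$, the set $D_0$ contains a path with excess at most $-Ks-u+Ck^2J$. Since $J=Cm$ and $u\ge C_1m$, this is at most $-Ks$ when $C_1$ is large. This gives \ref{S3}.
\end{proof}

\subsubsection{End of the proof of Lemma \ref{lem:seeds}}

It remains to show that bad levels exist. We begin with a deterministic lemma. Let $G=6^5$, let $k,\ell'\ge1$ and $\bar n\ge G^{k+1}\ell'$ be integers, let $u>0$, and let $g:\{0,\dots,\bar n\}\to\R$. For $G^{k+1}\ell'\le a\le\bar n-G^{k+1}\ell'$ and $1\le i\le k+1$, set
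\[M_i^-(a)=\max_{[a-G^i\ell',\,a]}g,\qquad M_i^+(a)=\max_{[a+\ell',\,a+G^i\ell']}g.\]
Call $a$ a \emph{step} of $g$ if $|M_i^+(a)-M_i^-(a)|\ge u$ for at least $k/2$ values of $i\le k$.

\begin{lemma}\label{lem:steps}
If $\max g-\min g\le ku/16$, then $g$ has at most $2^{1-k}\bar n$ steps.
\end{lemma}

\begin{proof}
Let $a$ be a step. Each of the two sequences $M_i^\pm(a)$ is nondecreasing, so it has at most $k/8$ increments of size at least $u/2$. Hence at least $k/4$ indices $i$ satisfy
\[|M_i^+(a)-M_i^-(a)|\ge u,\qquad M^+_{i+1}(a)<M^+_i(a)+u/2,\qquad M^-_{i+1}(a)<M^-_i(a)+u/2.\]
Label these indices with the sign of $M_i^+(a)-M_i^-(a)$, and the others with $0$.

Two steps $a<a'$ with the same nonzero label at $i$ cannot satisfy $2G^i\ell'\le a'-a\le(G-1)G^i\ell'$. Indeed, for the label $+$, the inclusions between the windows would give
\[M_{i+1}^+(a)\ge M_i^+(a')\ge M_{i+1}^-(a')+u/2\ge M_i^+(a)+u/2.\]
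For the label $-$, they would give
\[M_{i+1}^-(a')\ge M_i^-(a)\ge M_{i+1}^+(a)+u/2\ge M_i^-(a')+u/2.\]
Both are impossible.

Fix a sequence of labels, and consider the nested partitions of $\Z$ into intervals of length $G^i\ell'$. Suppose that the label at $i$ is nonzero. In each half of an interval of length $G^{i+1}\ell'$, the steps with this sequence are within $2G^i\ell'$ of each other. So they meet at most $6$ of its $G$ subintervals. There are therefore at most $2\bar n(6/G)^{k/4}=2\bar n6^{-k}$ steps with this sequence. Finally, there are $3^k$ sequences.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $C_2\ge1$ and let $m$ be large enough. Let $q\ge C_1m$ be a base. Suppose that, for some $j$, there is a $(C_0,K,\e^{-C_2m})$-seed with $\ell\le C_2L_j$ and $s\ge s_j/C_2$. Then the base $q$ has a bad level.
\end{lemma}

\begin{proof}
Suppose that all levels are good. Here the constants may depend on $C_2$. We have $p_*=\e^{-6C_2m}/8$. Set
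\[k=\lceil11C_2m\rceil,\qquad\ell'=2^m\ell,\qquad n=G^{k+1}\ell',\qquad u=Ks/8.\]
Let $j'\ge j$ be the smallest level with $L_{j'}\ge5n$. Then $j'-j\le Cm$, so $s_{j'}\le Cs$.

\emph{Optimal crossings are rigid.} By Lemma \ref{lem:good}(iii) at level $j'$, we have $\P(Z_i>Cs_{j'})\le\e^{-m}$ for all $i\le5n$. Lemmas \ref{lem:concave}(i) and \ref{lem:soft}(a) then give $0\le\E Z_{a,b}\le Cs$ for $n\le a,b\le3n$. So \eqref{eq:flat} holds for $m$ large.

Now apply Lemma \ref{lem:concave}(i), \eqref{eq:time} and Lemma \ref{lem:good}(i) at level $j'$, with a large constant $r$. For each $2n\le i\le5n$, with probability at least $1-\e^{-7C_2m}$, all subpaths $\pi$ of $\gamma_i$ satisfy
\[|X(\pi)|\le Cs\qquad\text{and}\qquad h(\Delta\pi)\ge-Cs.\]
Call such a crossing \emph{rigid}. The \emph{profile} of a crossing is the function which maps each height to the excess accumulated up to the first visit of that height. For $m$ large we have $2Cs\le ku/16$, so Lemma \ref{lem:steps} applies to the profile of a rigid crossing.

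Let $E_I$ be the event that $\gamma^I$ is not rigid or that $a$ is a step of its profile. By \eqref{eq:transfer},
\begin{equation}
\P(E_I)\le\frac{10}{p_*}\big(\e^{-7C_2m}+2^{1-k}\big)\le0.1 \label{eq:rare}
\end{equation}
for $m$ large.

\emph{A third highway creates a step.} Take $I=\{1,3\}$ and $I'=\{1,2,3\}$. Since $s\ge m/C_2$, Lemma \ref{lem:insert} applies for $m$ large. By \eqref{eq:rare}, with positive probability its conclusions hold for both sets, and neither $E_I$ nor $E_{I'}$ occurs. We work on this event.

The environments $T^I$ and $T^{I'}$ differ only in $Q_2$. Both optimal crossings contain $\sigma_1$ and then $\sigma_3$. By Lemma \ref{lem:insert}(iii), neither visits $Q_2$ before the start of $\sigma_1$ or after the end of $\sigma_3$. By uniqueness of optimal paths, the two crossings coincide up to the start of $\sigma_1$, and they coincide after the end of $\sigma_3$. By Lemma \ref{lem:insert}(ii),
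\[Z^I-Z^{I'}\ge Ks/2-Ks/4=2u.\]

Heights up to $a$ are first visited before $\sigma_1$. For $m$ large we have $\ell'-\ell^*>Cs$, so by rigidity the heights from $a+\ell'$ on are first visited after $\sigma_3$. The two profiles are thus equal on $[0,a]$, and differ by the constant $Z^I-Z^{I'}$ on $[a+\ell',\bar n]$. For each $i$, one of them therefore has $|M_i^+(a)-M_i^-(a)|\ge u$. So $a$ is a step of one of the two profiles, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:seeds}]
We first build a seed by hand. Let $w=[3mv]$. Let $D$ be the vertex set of a path of minimal length from $[mv]$ to $[2mv]$ which stays at a bounded distance from the line $\R v$. Then \ref{S1} holds with a constant depending only on $v$, and we take $C_0$ at least this large.

Recall that $\rho(v)=\mu(v)>t_{\min}\|v\|$. With probability at least $\e^{-Cm}$, all the times on this path are close enough to $t_{\min}$ for its excess to be at most $-cm$. So \ref{S3} holds with $s=cm/K$. By Lemma \ref{lem:soft}(a), the excesses in \ref{S2} are uniformly $o(m)$ in probability, so \ref{S2} holds for $m$ large.

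Choose $C_2$ large, and then fix $m$. By Lemma \ref{lem:growth} applied to this seed, the base $C_1m$ has a bad level. If a base $q$ has a bad level, Lemma \ref{lem:bad} gives a seed. This seed satisfies the hypothesis of Lemma \ref{lem:growth} for the base $2q$, which therefore has a bad level too. By induction, every base $q=2^iC_1m$ yields a $(C_0,K,\e^{-C_2m})$-seed with $s\ge q$. The lemma follows with $p=\e^{-C_2m}$.
\end{proof}

\section{The law of large numbers and its applications}\label{sec:appl}

\subsection{Proof of Theorem \ref{thm:main}}

Fix a unit vector $v$ and a linear form $\rho\le\mu$ with $\rho(v)=\mu(v)$. Suppose first that $f$ is regular, and let $\phi=F'(0)$. Given $\eps\in(0,1)$, choose $\lambda\in(0,\lambda_0]$ such that $F(\pm\lambda)\ge\pm\lambda\phi-\eps\lambda$. Put $\eta=\eps\lambda$.

If $x/\|x\|$ is close enough to $v$, then $0<h(x)\le\|x\|$ and $\mu(x)\le\rho(x)+\eta\|x\|$. By \ref{T1}, \ref{T2} and Lemma \ref{lem:soft}(b), outside an event of exponentially small probability,
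\[t(0,x)\le\mu(x)+\eta\|x\|\qquad\text{and}\qquad t_{\pm\lambda}(0,x)\ge\mu_{\pm\lambda}(x)-\eta\|x\|.\]
Let $\pi$ go from $0$ to $x$ with $T(\pi)\le t(0,x)+\eta\|x\|$. By \eqref{eq:F},
\[\pm\lambda N^f(\pi)\ge t_{\pm\lambda}(0,x)-T(\pi)\ge F(\pm\lambda)h(x)-4\eta\|x\|.\]
Hence
\begin{equation}
|N^f(\pi)-\phi h(x)|\le5\eps\|x\|. \label{eq:lln}
\end{equation}

For a general $f$, we may assume that $|f|\le1$. Multiply $f$ by the indicator that all the times in $B(R+1)$ are at least $\delta$. The result is regular. By \ref{T2}, the self-avoiding paths under consideration have at most $C\|x\|$ edges. By \ref{T3}, for small $\delta$, this truncation changes $N^f$ by at most $\eps\|x\|$ on all of them. Both statements fail with exponentially small probability.

So, for each $v$ and $\eps$, there is a number $c(v,\eps)$ such that the estimate of the theorem holds with $c(v,\eps)\|x\|$ in place of $c_f(x)$, for all $x$ with direction in an open neighborhood of $v$. If the neighborhoods attached to $(v,\eps)$ and $(v',\eps')$ meet, then $|c(v,\eps)-c(v',\eps')|\le\eps+\eps'$. Thus $c(v,\eps)$ converges as $\eps\to0$, and its limit $c_f(v)$ is continuous in $v$. We extend $c_f$ by homogeneity, and conclude by compactness of the unit sphere. \qed

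\begin{remk}
The proof does not assume that $v$ is an extreme direction of the limit shape. In fact, the number $\phi$ in \eqref{eq:lln} depends only on $\rho$ and $f$. Taking for $f$ the truncated coordinates of the next step shows that $\rho$ equals $\mu$ in a single direction, so that the limit shape is strictly convex.
\end{remk}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:env}]
By the Borel--Cantelli lemma, for each $f$ we have $N^f(\gamma(0,x))=c_f(x)+o(\|x\|)$ almost surely. This gives (i), and $c_1(v)\ge1$.

Fix a range $R$. The map $E\mapsto c_{\mathbf 1_E}(v)/c_1(v)$ is a finitely additive probability on the measurable sets of local configurations of range $R$. By \ref{T2} and \ref{T3}, it is uniformly small when the passage times allowed by $E$ form an event of small probability. It is therefore countably additive, and its marginal on the passage times is absolutely continuous with respect to the product law. These measures are consistent as $R$ varies, so they define $\mathbb Q_v$. Applying the almost sure convergence to a countable convergence-determining family of observables gives (iii), and (ii) is a special case.
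\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shift}]
For $b\ge0$, the law of $T(e)+b$ satisfies \eqref{eq:lc}. Let $c^{(b)}$ be the corresponding value of $c_1(v)$. Evaluating the times $T+b'$ on the geodesics of $T+b$ gives
\[\mu^{(b')}(v)\le\mu^{(b)}(v)+(b'-b)c^{(b)}.\]
For $b$ and $b'$ in a bounded set, the geodesics have at most $C\|x\|$ edges with high probability. So, when $b'$ is close to $b$, a geodesic for $T+b'$ is within $\eta\|x\|$ of being optimal for $T+b$. By Theorem \ref{thm:main}, $c^{(b')}\to c^{(b)}$ as $b'\to b$. The displayed inequality, and the one obtained by exchanging $b$ and $b'$, show that the derivative exists and equals $c^{(b)}$.
\end{proof}

\appendix

\section{Consequences of concavity}\label{app:concave}

\begin{proof}[Proof of Lemma \ref{lem:concave}(i)]
The variable $Y$ is a concave function of the passage times. By Pr\'ekopa's theorem on the marginals of log-concave functions \cite{Prekopa}, $H(t)=\P(Y\ge t)$ is log-concave. For an infinite family, take a decreasing limit. The variable $H(Y)$ dominates a uniform variable on $[0,1]$, so Jensen's inequality gives
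\begin{equation}
\P(Y\ge\E Y)\ge\exp\big(\E\log H(Y)\big)\ge1/\e. \label{eq:grunbaum}
\end{equation}
If $\E Y\ge0$, then for $s'>s$ and $r\ge1$,
\[\log H(rs')\le r\log H(s')-(r-1)\log H(0)\le-rk+r-1\le-rk/2.\]
Let $s'$ decrease to $s$. The bound on the norm follows by integration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:concave}(ii)]
Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function. Let $g$ be the increasing map which sends the Gaussian law to $\L$. We first show that $g''\le C$.

Let $I(t)$ be the density of $\L$ at its quantile of order $t$. By \eqref{eq:lc}, $I$ is positive and concave on $(0,1)$. We have $g'=\varphi/I(\Phi)$. Concavity gives $-I'(t)\le I(t)/(1-t)$. So, with $\chi=\varphi/(1-\Phi)$,
\[g''(x)\le g'(x)(\chi(x)-x)\quad\text{almost everywhere.}\]
For $x\ge0$ we have $I(\Phi)\ge c(1-\Phi)$, so $g''\le C\chi(\chi-x)\le C$. For $x\le0$, put $t=\Phi(x)$. Then $g''(x)\le C(1+x^2)t/I(t)$. The function $t/I(t)$ is nondecreasing, so it is bounded on $(0,1/2]$, and
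\[\frac t{I(t)}\log\frac1{2t}\le\int_t^{1/2}\frac{du}{I(u)}=g(0)-g(x)\le g(0).\]
Since $\log(1/(2t))\ge x^2/2$, we again get $g''\le C$.

Write $T(e)=g(\xi_e)$, where $\xi$ is a standard Gaussian vector indexed by the finitely many edges involved. Then $Y(\xi)-C|\xi|^2$ is concave, where $|\cdot|$ is the Euclidean norm.

Let $W$ be a standard Brownian motion of the same dimension. We use two results of F\"ollmer, presented in \cite{Lehec}. First, for an adapted process $u$, the law of $W_1+\int_0^1u$ has relative entropy at most $\frac12\E\int_0^1|u|^2$ with respect to the Gaussian law. Second, if $\P(\xi\in E)\ge\e^{-J}$, there is an adapted $u$ such that $W_1+\int_0^1u\in E$ almost surely and $\E\int_0^1|u|^2\le2J$. This is the drift of Brownian motion conditioned to end in $E$. It is smooth in space before time $1$, so it can be constructed on any given Brownian motion.

Take such drifts $u^0$ for $\{Y\ge t+s\}$ and $u^1$ for $\{Y\le t\}$, on the same Brownian motion. Call their endpoints $\xi^0$ and $\xi^1$, and put $\xi^2=\xi^1+k(\xi^1-\xi^0)$. By concavity,
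\[Y(\xi^2)\le Y(\xi^1)+k\big(Y(\xi^1)-Y(\xi^0)\big)+Ck(k+1)|\xi^1-\xi^0|^2.\]
We have $\E|\xi^1-\xi^0|^2\le8J$. Hence $Y(\xi^2)\le t-ks+Ck^2J$ with probability at least $1/2$. The drift of $\xi^2$ is $(k+1)u^1-ku^0$, so its law has relative entropy at most $(2k+1)^2J$. An event which has probability at least $1/2$ under a law of relative entropy at most $J'$ has Gaussian probability at least $\e^{-2J'}/4$. This concludes the proof.
\end{proof}

\section{Coarse-graining estimates}\label{app:coarse}

We prove Lemma \ref{lem:soft}. In this appendix, the constants may depend on $f$.

\begin{proof}[Proof of (a)]
For a finite $\eps n$-net of endpoints, the convergence follows from the subadditive ergodic theorem. Moving an endpoint by $\eps n$ changes $t_\lambda$ by at most $C\eps n$, by \ref{T2}. This gives the uniform convergence. In the slab, first move the endpoints to distance $\eps n$ from its boundary. Then divide the segment between them into parts of length at most $\eps^2n$. By \ref{T2}, the optimal paths for these parts stay in the slab with probability tending to $1$.

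For $\lambda_0$ small, \eqref{eq:time} remains true with $X_\lambda$ in place of $X$. Comparing with a straight path, we see that $T(\gamma_n)$ has an exponential tail beyond $Cn$. By \ref{T2}, so does $|\gamma_n|$. Hence $Z_n/n\to F(\lambda)$ in $L^1$.

The lower bound on $\E Z_{a,b}$ follows from $Z_{a,b}\ge Z_{a+b}$. For the upper bound, concatenate two slab geodesics for $T$ in the direction $v$. Their mean excess is $o(n)$, and the terms in $\lambda$ have mean at most $C|\lambda|n$.

When $\lambda=0$, restarting from the end of $\gamma_a$ gives $\E Z_{a,b}\le\E Z_a+\E Z_b$. So $\E Z_n$ is subadditive, and $\E Z_n\ge nF(0)=0$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\eps'>0$ and tile $\Z^d$ by boxes of side $r$. Call a box \emph{defective} if it contains a vertex $x$ such that $t_{\lambda'}(x,y)<\mu_{\lambda'}(y-x)-\eps'r$ for some $y$ with $\|y-x\|\le r$, the infimum being restricted here to paths with at most $r$ edges. By (a), this has probability tending to $0$ as $r\to\infty$.

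Let $U$ be the maximal time of a self-avoiding path with at most $Cr$ edges starting in the box. By optimality, the portion of $\gamma$ between its first and last visits to the box has time at most $3U+8$. Let $Y=(3U+8)/r$ if the box is defective, and $Y=0$ otherwise. These variables have a bounded range of dependence on the lattice of boxes. By \ref{T2}, $\E\e^{tY}\to1$ as $r\to\infty$, for each $t$.

The path $\gamma$ visits a connected set of at most $CMn/r$ boxes. By \ref{T3}, the total time of the above portions, over the defective boxes, is an arbitrarily small multiple of $n$ when $r$ is large. By \ref{T3} again, few edges of $\gamma$ have a very small time. Hence at most $\eps'n$ edges of $\gamma$ start in a defective box, outside an event of exponentially small probability.

Now cut each path of $\cF$ as follows. From a vertex in a defective box, take one edge. From any other vertex, take $r$ edges, or the rest of the path if it is shorter. There are at most $(M+1)n/r$ pieces of the second kind. By the subadditivity of $\mu_{\lambda'}$, the sum in (b) is at least
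\[-C\eps'n-(\eps'r+1)(M+1)n/r.\]
Take $\eps'$ small, and then $r$ large.
\end{proof}

In the last two proofs, all bounds hold with probability tending to $1$. We denote by $\cF^c$ the family of the remaining portions of $\gamma_n$. By (a), $X(\gamma_n)\le C|\lambda|n+o(n)$. Apply (b) with $\lambda'=0$ to $\cF^c$. Given $\eps'>0$, for $r$ large and $|\lambda|$ small, we get
\begin{equation}
\sum_{\pi\in\cF}X(\pi)\le2\eps'n\quad\text{for every family $\cF$ of at most $n/r$ subpaths of }\gamma_n. \label{eq:small}
\end{equation}

\begin{proof}[Proof of (c)]
Let $\gamma^a$ be the portion of $\gamma_n$ between its first and last visits to height $a$. Call $a$ \emph{long} if $|\gamma^a|\ge Cr$. By the Vitali covering lemma, there is a family $\cF$ of portions $\gamma^a$, with $a$ long, which covers at least a third of the edges of all such portions. It has at most $n/r$ members, and their displacements have height $0$.

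By (b), \eqref{eq:cone} and \eqref{eq:small}, we have $\sum_{\cF}\|\Delta\pi\|\le C\eps'n$, and hence $\sum_{\cF}T(\pi)\le C\eps'n$. By \ref{T3}, few edges of $\gamma_n$ have time less than $\sqrt{\eps'}$. So, for $\eps'$ small, $\cF$ has at most $10^{-5}n$ edges, and at most $3\cdot10^{-5}n$ heights are long.

If $a$ is not long, replace $\gamma^a$ by a path in $S(0,a)$ with at most $Cr$ edges. The new path is allowed in the definition of $Z_{a,n-a}$. Hence $Z_{a,n-a}-Z_n\le C_r(1+U_a)$, where $U_a$ is the total time of the edges within distance $Cr$ of the vertices $x\in\gamma_n$ with $|h(x)-a|\le R+1$. By \ref{T3}, $\sum_aU_a\le C_rn$. For $s_f$ large, at most $10^{-4}n$ heights therefore satisfy $Z_{a,n-a}>Z_n+s_f$.
\end{proof}

\begin{proof}[Proof of (d)]
Replacing $f$ by $-f$, it suffices to treat $\lambda>0$. Let $\eps''>0$. Choose $\lambda'>0$ such that $|F(\lambda')/\lambda'-\phi_+|\le\eps''$, and put $\eps'=\eps''\lambda'$. By (b), \eqref{eq:F} and \eqref{eq:small}, for $r$ large and $\lambda$ small,
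\[\lambda'\sum_{\pi\in\cF}N^f(\pi)\ge F(\lambda')\sum_{\pi\in\cF}h(\Delta\pi)-3\eps'n.\]
Since $|\gamma_n|\le Cn$, the sum in (d) is at least $-C\eps''n$. After doubling $r$, the same bound holds for $\cF^c$.

On the other hand, $X(\gamma_n)\ge-o(n)$, and $F(\lambda)\le\lambda\phi_+$ by concavity. Therefore
\[N^f(\gamma_n)=\frac{Z_n-X(\gamma_n)}\lambda\le\phi_+n+o(n).\]
The sums of $N^f$ over $\cF$ and over $\cF^c$ add up to $N^f(\gamma_n)$, with an error of at most $4Rn/r$. So, for $r$ large, the sum in (d) is also at most $C\eps''n$. Take $\eps''$ small.
\end{proof}

\end{document}
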